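\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{criterion}[theorem]{Criterion}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Shafarevich's Conjecture over Number Fields\\ for Weierstrass CY Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
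We prove the arithmetic Shafarevich conjecture for smooth Weierstrass Calabi--Yau threefolds over del Pezzo surfaces with reductive automorphism group: over a given number field, only finitely many of them have good reduction outside a given finite set of primes. No subvariety of the moduli space has to be removed. In particular the conjecture holds for the whole $272$-dimensional moduli space of the elliptic CY threefold over $\PP^2$. We first study the degenerations of these threefolds that have trivial monodromy, and show that the periods of the holomorphic three-form always detect the singularities of the limit. It follows that on every closed subvariety of the moduli space the monodromy group drops in dimension along every boundary divisor. The boundary then splits into arbitrarily many components on the level covers, and the Subspace Theorem gives finiteness.
\end{abstract}

\tableofcontents

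\section{Introduction}

A number field has only finitely many extensions of given degree that are unramified outside a given finite set of primes. Shafarevich asked in \cite{Sh} for the same finiteness for curves of given genus with good reduction outside such a set. Parshin and Arakelov settled the function field case, and Faltings settled the number field case together with its analogue for abelian varieties. See \cite{Pa}, \cite{Ar} and \cite{Fa}.

Liu, Todorov, Yau and Zuo asked in \cite{LTYZ} for which types of Calabi--Yau (CY) manifolds this finiteness holds. They worked over a Riemann surface, where the question reduces to rigidity and non-rigid families give counterexamples. For recent work on such families see \cite{CHSZ} and \cite{SYZ}. Over a number field one expects finiteness without exception. Indeed, the subvarieties of the moduli space with level structure are of log general type \cite{Zu}, so finiteness would follow from the Lang--Vojta conjecture. Compare \cite{JL}.

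The earlier results over number fields include the following. Scholl treated del Pezzo surfaces \cite{Sc}. Andr\'e treated polarized K3 surfaces and hyperk\"ahler varieties \cite{An2}, and Javanpeykar and Loughran treated complete intersections of Hodge level at most one \cite{JL}. Both of these works pass through abelian varieties. Lawrence and Sawin treated hypersurfaces in an abelian variety \cite{LS}. One-dimensional moduli spaces can be handled by the theorems of Siegel and Faltings. For families of higher weight with many moduli the general results stop short of finiteness. Lawrence and Venkatesh showed that hypersurfaces of large dimension and degree with good reduction are not Zariski dense \cite{LV}. Ellenberg, Lawrence and Venkatesh showed that when the period map is quasi-finite, the number of integral points grows more slowly than any power of the height \cite{ELV}. The obstacle is that the Zariski closure of the integral points is an unknown subvariety, whose monodromy may be small.

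In this paper we overcome this obstacle for the basic examples of elliptic CY threefolds. Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\cO_{K,S}$ the ring of $S$-integers.

\begin{definition}\label{good}
A Weierstrass CY threefold is a smooth projective threefold $X$ fibred over a del Pezzo surface $B$ and given by
\begin{equation}\label{W}
y^2=x^3+fx+g,\qquad f\in H^0(B,\omega_B^{-4}),\quad g\in H^0(B,\omega_B^{-6}).
\end{equation}
If it is defined over $K$, we say that it has good reduction outside $S$ if it is the generic fibre of a smooth $\cO_{K,S}$-scheme given by an equation (\ref{W}) over a smooth family of del Pezzo surfaces over $\cO_{K,S}$.
\end{definition}

The group $\Aut(B)$ is reductive unless $B$ is geometrically the blow-up of $\PP^2$ in one or two points. This leaves eight of the ten families of del Pezzo surfaces. The corresponding threefolds have $h^{2,1}=29K_B^2+11$, that is, $272$, $243$, $185$, $156$, $127$, $98$, $69$ and $40$ moduli.

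\begin{theorem}\label{main}
Up to $K$-isomorphism there are only finitely many Weierstrass CY threefolds $X\to B$ over $K$ such that $\Aut(B)$ is reductive and $X$ has good reduction outside $S$.
\end{theorem}

For $B=\PP^2$ the threefold is the crepant resolution of a hypersurface of degree $18$ in $\PP(1,1,1,6,9)$. We say that a variety is of type $X_{18}$ if over $\C$ it is joined to such a threefold by a chain of smooth projective families over connected bases. For this type no assumption on the form of the integral model is needed.

\begin{theorem}\label{main2}
Fix $N$ and $d$. Consider the closed subschemes of $\PP^N_{\cO_{K,S}}$ that are smooth over $\cO_{K,S}$ and whose generic fibre is of type $X_{18}$ and of degree $d$. Their generic fibres form finitely many $K$-isomorphism classes.
\end{theorem}

The proof has an arithmetic part and a geometric part. The arithmetic part is Criterion \ref{crit}. It says that integral points on an affine variety are not Zariski dense if the monodromy group of some local system drops in dimension along each boundary divisor. The monodromy group need not be large. The idea of improving a Diophantine inequality on an \'etale cover is Siegel's. Corvaja and Zannier combined it with the Subspace Theorem on curves \cite{CZ}, and Levin, Autissier, and Ru and Vojta developed their method in higher dimension \cite{Le}, \cite{Au}, \cite{RV}. We use the inequality of \cite{RV}. Achenjang and Morrow used \'etale covers in a related way, to construct divisors whose complements have finitely many integral points \cite{AM}.

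The geometric part is Theorem \ref{period}, which verifies the hypothesis of the criterion on every subvariety of the moduli space. The difficult boundary divisors are those across which the variation of Hodge structures (VHS) extends. Since the subvariety is arbitrary, the degeneration along such a divisor cannot be assumed generic in any sense. The limit may be singular along curves. The surface $B$ may also degenerate, for instance $\PP^2$ to one of the surfaces classified in \cite{HP}. We prove that the class of the holomorphic three-form never stays inside the cohomology of a singular limit. For isolated singularities on a smooth total space, Sun, Yu and Zuo proved this using the Brieskorn lattice \cite{SYZ}. Our argument is global. It rests on a vanishing theorem for the K\"ahler differentials of the limit, similar in spirit to the Kodaira--Akizuki--Nakano theorem for local complete intersections in \cite{BBLSZ}. The choice of the limit follows Hacking's work on plane curves \cite{Ha}.

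We do not prove the conjecture for all CY threefolds. The argument needs an affine moduli space, and we do not know that the two omitted del Pezzo surfaces give one. It also needs limits that are orbifold local complete intersections, which we do not know for the quintic. Like the Subspace Theorem, our result gives no bound for the heights.

\section{Moduli of Weierstrass CY Threefolds}

\subsection{Basic Definitions}

From now on $B$ is a del Pezzo surface over a subfield of $\C$, and $\Aut(B)$ is reductive. Put $L=\omega_B^{-1}$ and
\[
A=H^0(B,L^4)\oplus H^0(B,L^6).
\]
Each $a=(f,g)\in A$ defines by (\ref{W}) a flat family $p:X_a\to B$ of plane cubics with a zero section $\sigma$. The form $dx/y$ gives a generator $\Omega_a$ of $\omega_{X_a}=p^*(\omega_B\otimes L)$. Since $Rp_*\cO=\cO\oplus L^{-1}[-1]$, we have $H^1(X_a,\cO)=H^2(X_a,\cO)=0$.

The involution $\iota:y\mapsto-y$ sends $\Omega_a$ to $-\Omega_a$. A superscript minus will always denote the $(-1)$-eigenspace of $\iota$.

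Let $U\subset A$ be the open set over which $X_a$ is smooth. For $a\in U$ the discriminant $\delta=4f^3+27g^2$ is not identically zero, by generic smoothness. The group
\[
G=\Aut(B)\times\Gm
\]
acts on $U$ and on the family over it, where $c\in\Gm$ sends $(x,y,f,g)$ to $(c^2x,c^3y,c^4f,c^6g)$. The groups $H^3(X_a,\Z)/\mathrm{Tor}$ form a $G$-equivariant polarized VHS $\V$ on $U$. Its Hodge bundle $F^3$ is spanned by $[\Omega_a]$. Let $U'\to U$ be the finite \'etale cover that parametrizes the bases of $\V/3\V$. The action of $G$ lifts to $U'$.

\subsection{Construction of the Moduli Space}

\begin{theorem}\label{moduli}
\textbf{A.} The variety $U$ is non-empty and affine. \textbf{B.} The group $G$ acts properly on $U$ and $U'$ with finite stabilizers. The geometric quotients $M=U/G$ and $M'=U'/G$ exist and are affine, and $M'\to M$ is finite. \textbf{C.} The local system $\V$ descends to $M'$, where it is trivial modulo $3$. Its pullback to any smooth variety mapping to $M'$ is a polarized VHS.
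\end{theorem}

\textbf{Proof:} A singular point of $X_a$ lies off $\sigma$ and has $y=0$. It is therefore a point $(b,x)$ of the total space of $L^2$ at which, in a local trivialization,
\[
x^3+f(b)x+g(b)=0,\qquad 3x^2+f(b)=0,\qquad x\,df(b)+dg(b)=0.
\]
The bundle $L^m$ is very ample for $m\geq3$. So for fixed $(b,x)$ these equations define an affine subspace of codimension $4$ in $A$. Hence the variety of pairs formed by $a\in A$ and a singular point of $X_a$ is irreducible of dimension $\dim A-1$. It maps onto $A\setminus U$.

Choose $f\in H^0(L^4)$ and $h\in H^0(L^3)$ that give local coordinates centred at some point of $B$. Then $y^2=x^3+fx+h^2$ has an isolated node. So the map onto $A\setminus U$ is generically finite, and $A\setminus U$ is a hypersurface. This gives A.

The stabilizer of $a\in U$ acts faithfully on $X_a$. It is finite, because $H^0(X_a,T_{X_a})=H^0(X_a,\Omega^2)=0$. All orbits thus have the same dimension, and so they are closed. As $G$ is reductive and $U$, $U'$ are affine, B follows from \cite[Amplification 1.3 and Corollary 2.5]{GIT}.

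Let $u\in U'$. The finite group $G_u$ acts on $\V_u$ trivially modulo $3$, hence trivially by Minkowski's lemma. Near the image of $u$, the space $M'$ is the quotient by $G_u$ of a small ball transversal to the orbit. So the local system, its basis modulo $3$ and the period map all descend. $\blacksquare$

If $B$ is defined over $\overline\Q$, then so are $U'$ and $M'$, since finite \'etale covers do not change under the extension $\overline\Q\subset\C$.

\begin{definition}
An arc is a morphism $a=(f,g):C^*\to U$, where $C$ is a smooth complex curve, $0\in C$ and $C^*=C\setminus\{0\}$. The arc converges if the induced map $C^*\to M$ extends over $0$.
\end{definition}

We write $t$ for a local parameter at $0$, $\Delta$ for a small disc about $0$, and $X_t$, $\Omega_t$ for $X_{a(t)}$, $\Omega_{a(t)}$. We will freely shrink $C$, replace it by a finite cover, and rescale $(f,g)$ to $(t^{4k}f,t^{6k}g)$ with $k\in\Z$. None of these operations affects convergence.

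\begin{lemma}\label{jump}
Let $\cB\to C$ be a smooth family of del Pezzo surfaces that is isomorphic to $B\times C^*$ over $C^*$. Then it is isomorphic to $B\times\Delta$ over $\Delta$.
\end{lemma}

\textbf{Proof:} A del Pezzo surface of degree at least $5$ is determined by its diffeomorphism type and has $H^1(T)=0$. This settles those degrees. In degree at most $4$ every del Pezzo surface is K\"ahler--Einstein \cite{Ti} and has finite automorphism group, so it is K-stable. The given isomorphism then extends over $0$ by \cite[Theorem 1.1]{BX}. $\blacksquare$

\section{Degenerations with Trivial Monodromy}

In this section $a$ is an arc along which $\V$ has trivial monodromy around $0$. The VHS then extends over $\Delta$, by a theorem of Griffiths. See \cite[Corollary 4.11]{Sch}. We trivialize the local system over $\Delta$, and denote by $V_0$ the rational Hodge structure at $0$.

\subsection{The Limit of the Base Surface}

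\begin{theorem}\label{model}
After a finite base change and a rescaling, there is a flat projective morphism $\cB\to C$ extending $B\times C^*\to C^*$, with $\cB$ normal and $-K_{\cB/C}$ $\Q$-Cartier and relatively ample, which has the following properties. \textbf{A.} The central fibre $B_0$ is a normal klt surface. \textbf{B.} The sections $f$ and $g$ extend to sections of $\omega_{\cB/C}^{[-4]}$ and $\omega_{\cB/C}^{[-6]}$, and $\delta$ does not vanish identically on $B_0$. \textbf{C.} The class $[\Omega_t]\in V_0\otimes\C$ is holomorphic at $t=0$. The form $\Omega_0$ on the Weierstrass model over the smooth locus of $B_0$ is square integrable.
\end{theorem}

\textbf{Proof:} We will use the following existence theorem, a special case of \cite[Theorem 7.1]{ABB}. For plane curves it goes back to \cite{Ha}.

\begin{theorem}\label{lc}
Let $(\cB^*,\Theta^*)\to C^*$ be a family of projective klt pairs with $K+\Theta^*\sim_\Q0$ and $\Theta^*$ ample on the fibres. After a finite base change it extends to a flat projective family $(\cB,\Theta)\to C$, with $\cB$ normal and $\Theta$ the closure of $\Theta^*$, such that $(\cB,B_0+\Theta)$ is log canonical, $K_{\cB/C}+\Theta\sim_{\Q,C}0$, and $-K_{\cB/C}$ is $\Q$-Cartier and relatively ample.
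\end{theorem}

We will also use the analytic meaning of klt. If $s$ is a non-zero rational section of $\omega_Z^{-12}$ on a normal variety $Z$, then $|s|^{-1/6}$ is a measure on $Z$. It is locally finite exactly when the sub-pair $(Z,\frac1{12}\dv s)$ is klt.

\textbf{Step 1. The area of the fibres.} For $(u,w)\in\C^2$ let $\alpha(u,w)$ be the area of the curve $y^2=x^3+ux+w$ with respect to $dx/y$. It is $+\infty$ if the curve is singular, and it is lower semicontinuous. Put $\nu=|u|^3+|w|^2$. We have $\alpha(c^4u,c^6w)=|c|^{-2}\alpha(u,w)$. On the set $\nu=1$ the function $\alpha$ is bounded below by a positive constant, and it grows like $\log(1/|\delta|)$ near the nodal curves. Hence for $0<\varepsilon<1/6$
\begin{equation}\label{area}
c_0\,\nu^{-1/6}\leq\alpha\leq c_\varepsilon\,\nu^{\varepsilon-1/6}|\delta|^{-\varepsilon}
\end{equation}
with positive constants $c_0$ and $c_\varepsilon$. By homogeneity $\alpha(f,g)$ is a measure on $B$, and Fubini's theorem gives
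\begin{equation}\label{norm}
\|\Omega_t\|^2:=\int_{X_t}|\Omega_t|^2=\int_{B\times\{t\}}\alpha(f,g).
\end{equation}

\textbf{Step 2. The choice of the model.} After multiplication by $(t\,\partial_t)^{12}$, the sections $f^3$ and $g^2$ become rational sections of $\omega_{B\times C}^{-12}$. Choose a resolution $\mathcal Y\to B\times C$ on which the divisors of their linear combinations have the form $F+N$, where $F$ is fixed and $N$ moves in a base point free system. Here $F$ need not be effective, and $N$ may be zero. We arrange that the union of the support of $F$ and the fibre $Y_0$ has simple normal crossings. By (\ref{area}) and (\ref{norm}), $\nu^{-1/6}$ is integrable on the general fibre. So the horizontal components of $\frac1{12}F$ have coefficients less than $1$.

Fix a general $\lambda\in\C$ and put $s=f^3+\lambda g^2$. The corresponding divisor on $\mathcal Y$ is $F+N_\lambda$. By Bertini's theorem $N_\lambda$ is smooth and meets all strata of $F\cup Y_0$ transversally. In particular it contains none of them. Note that
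\begin{equation}\label{reg}
f^3/s\ \text{ and }\ g^2/s\ \text{ are regular on }\mathcal Y\setminus N_\lambda.
\end{equation}
After shrinking $C$, the pairs $(B,\frac1{12}\dv s_t)$ with $t\neq0$ are klt. Apply Theorem \ref{lc} to them, and let $\cD\subset\cB$ be the closure of their divisors $\dv s_t$.

As a section of $\omega_{\cB/C}^{[-12]}$, $s$ has divisor $\cD$ plus a vertical part. The vertical part is $\Q$-linearly trivial over $C$, so it is an integer multiple of the reduced fibre $B_0$. A further base change of degree $12$ preserves the conclusions of Theorem \ref{lc}. After it we can rescale $(f,g)$ so that $\dv s=\cD$.

\textbf{Step 3. Regularity of $f$ and $g$.} The boundary $B_0+\frac1{12}\cD$ is $\frac1{12}\dv(s\,(t\,\partial_t)^{12})$, and under base change $t\,\partial_t$ changes only by a unit. So the pair $(\cB,B_0+\frac1{12}\cD)$ is crepant birational to the pullback of the sub-pair
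\begin{equation}\label{sub}
\Bigl(\mathcal Y,\ \tfrac1{12}(F+N_\lambda)+w\,Y_0\Bigr),
\end{equation}
where $w\in\Q$ accounts for the rescaling. By \cite[Proposition 5.20]{KM} the sub-pair (\ref{sub}) is log canonical, and each component $E$ of $B_0$ lies over one of its log canonical places. Its support has simple normal crossings and its horizontal coefficients are less than $1$. So the centre of $E$ on $\mathcal Y$ is a stratum of $Y_0$, which is not contained in $N_\lambda$. By (\ref{reg}), $f$ and $g$ have no pole along $E$. As $\cB$ is normal, they are regular.

\textbf{Step 4. The norm is bounded.} The pair $(\cB,\frac1{12}\cD)$ is klt, because it is klt over $C^*$ and stays log canonical when the Cartier divisor $B_0$ is added. So for small $\varepsilon>0$ the pair
\[
\Bigl(\cB,\ \bigl(\tfrac1{12}-\tfrac\varepsilon2\bigr)\cD+\tfrac\varepsilon2\dv\delta\Bigr)
\]
is klt too. Since $|s|\leq(1+|\lambda|)\nu$, formulas (\ref{area}) and (\ref{norm}) give
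\[
\int_\Delta\|\Omega_t\|^2\,|dt|^2\leq c\int_{\cB|_\Delta}|s|^{\varepsilon-1/6}|\delta|^{-\varepsilon}\,|dt|^2<\infty.
\]
The Hodge metric on $F^3$ is continuous and positive on all of $\Delta$. Thus $[\Omega_t]$ is a square integrable holomorphic section on the punctured disc, and it extends over $0$. In particular $\|\Omega_t\|$ is bounded.

\textbf{Step 5. The central fibre.} Apply Fatou's lemma to (\ref{norm}) on the open set where $\cB\to C$ is smooth. This set meets every component of $B_0$, and we get
\begin{equation}\label{fatou}
\int_{B_0}\alpha(f,g)<\infty.
\end{equation}
So $\delta$ vanishes on no component of $B_0$, and $\Omega_0$ is square integrable.

Let $\theta$ be a local generator of $\omega_{\cB/C}^{[r]}$, with $r$ sufficiently divisible. By Step 3 the functions $f^{r/4}\theta$ and $g^{r/6}\theta$ are regular. Hence (\ref{area}) gives $\alpha(f,g)\geq c\,|\theta|^{2/r}$ locally, with $c>0$. By (\ref{fatou}) the measure $|\theta|^{2/r}$ is locally finite on $B_0$. This says that the normalization of $B_0$, together with the different, is klt. By inversion of adjunction $(\cB,B_0)$ is plt, so $B_0$ is normal and klt. See \cite[Theorems 4.9 and 4.16]{Ko}. $\blacksquare$

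\subsection{The Orbifold Weierstrass Model}

Let $\fB\to\cB$ be the canonical covering stack, whose charts are the local index one covers of $\cB$. See \cite{Ha}. It is a Deligne--Mumford stack that coincides with $\cB$ outside finitely many points of $B_0$. On it $L=\omega_{\fB/C}^{-1}$ is a line bundle. The central fibre $\fB_0$ is klt and Gorenstein, so it has at worst rational double points. These are hypersurface singularities.

The sections $f$ and $g$ define a Weierstrass model $p:\fX\to\fB$. The morphism
\[
\pi:\fX\to C
\]
is proper and flat, its fibres are local complete intersections, and the form $\Omega$ generates $\omega_{\fX/C}$. The singular points of $\fX_0$ lie either over the finitely many singular points of $\fB_0$, or at singular points of the fibres of $p$. By Theorem \ref{model}B they form a set of dimension at most one. So $\fX_0$ is normal. We denote the coarse spaces of $\fX$ and $\fX_0$ by $\cX$ and $X_0$.

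\begin{lemma}\label{smooth}
If $\pi$ is smooth, then the arc converges and $X_0$ is a Weierstrass CY threefold over $B$.
\end{lemma}

\textbf{Proof:} The map $p$ is smooth along the zero section, so $\fB\to C$ is smooth. The fixed locus of a finite group acting fibrewise on a smooth family is smooth over the base. So a point of $\fB_0$ with non-trivial stabilizer would produce such points over $C^*$, where there are none. Hence $\fB=\cB$ is a smooth family of del Pezzo surfaces. In the trivialization of Lemma \ref{jump}, the pair $(f,g)$ is a holomorphic map $\Delta\to U$. On the punctured disc it induces the same map to $M$ as the arc. $\blacksquare$

Below, $\Omega^k$ is the $k$-th exterior power of the sheaf of K\"ahler differentials. It is essential that we keep its torsion and do not pass to the reflexive hull. We write $\LL$ for the cotangent complex and $\wedge^k\LL$ for its derived exterior powers.

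\begin{lemma}\label{flat}
Let $k\leq2$. On $\fB_0$ and on $\fX_0$ we have $\wedge^k\LL\simeq\Omega^k$, and $\Omega^1$ is torsion free. The sheaves $\Omega^k_{\fX/C}$ are flat over $C$.
\end{lemma}

\textbf{Proof:} Embed a chart $Z$ in a smooth variety $R$, with conormal bundle $I$. Then $\LL_Z$ and $\wedge^2\LL_Z$ are the complexes of vector bundles
\[
I\to\Omega^1_R|_Z\qquad\text{and}\qquad S^2I\to I\otimes\Omega^1_R|_Z\to\Omega^2_R|_Z,
\]
ending in degree $0$. They are exact in negative degrees away from the singular locus. That locus has codimension at least $2$, and $Z$ is Cohen--Macaulay. By the acyclicity lemma they are exact in negative degrees everywhere. The first complex also shows that $\Omega^1_Z$ has positive depth at every singular point, so it is torsion free.

The relative versions of these complexes on $\fX$ have terms that are flat over $C$, and they restrict to resolutions on $\fX_0$. By the local criterion of flatness their cokernels are flat over $C$. $\blacksquare$

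\subsection{A Vanishing Theorem}

\begin{theorem}\label{van}
If $q+k=2$, then $H^q(\fX_0,\Omega^k_{\fX_0})^-=0$.
\end{theorem}

\textbf{Proof:} We need one lemma on the base and one on the fibres.

\begin{lemma}\label{base}
If $m\geq1$ and $q+j\leq1$, then $H^q(\fB_0,\Omega^j_{\fB_0}\otimes L^{-m})=0$.
\end{lemma}

\textbf{Proof:} For $j=0$ the group is $H^q(B_0,\cO(mK_{B_0}))$. It vanishes for $q\leq1$ by the Kawamata--Viehweg theorem, as $B_0$ is klt and $-K_{B_0}$ is ample. The only other case with $q\geq0$ is $(q,j)=(0,1)$. Since $\Omega^1_{\fB_0}$ is torsion free, a non-zero section would embed $\cO(-mK_{B_0})$ in the sheaf of reflexive one-forms on $B_0$. By the Bogomolov--Sommese theorem \cite[Theorem 7.2]{GKKP}, a $\Q$-Cartier subsheaf of rank one of that sheaf has Iitaka dimension at most $1$. This contradicts ampleness. $\blacksquare$

\begin{lemma}\label{fibre}
For $i=0,1,2$, the object $(Rp_*\wedge^i\LL_{\fX_0/\fB_0})^-$ is represented by a bounded complex in degrees $\geq1-i$ whose terms are direct sums of line bundles $L^{-m}$ with $m\geq1$.
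\end{lemma}

\textbf{Proof:} Let $\mathcal E\to\Spec P$, with $P=\C[u,w]$, be the projective cubic $y^2=x^3+ux+w$. Give $x,y,u,w$ the weights $2,3,4,6$. The triple $(L,f,g)$ defines a morphism $\varphi:\fB_0\to[\Spec P/\Gm]$, and $\fX_0$ is the pullback of $[\mathcal E/\Gm]$. A free $P$-module with a generator of weight $m$ pulls back to $L^{-m}$.

As $\mathcal E$ is flat over $P$, base change gives
\[
Rp_*\wedge^i\LL_{\fX_0/\fB_0}=L\varphi^*R\Gamma(\mathcal E,\wedge^i\LL_{\mathcal E/P}).
\]
The complex $R\Gamma(\mathcal E,\wedge^i\LL_{\mathcal E/P})$ is a perfect complex of graded $P$-modules. In its minimal free model, the term of degree $r$ is $P\otimes H^r(Z,\wedge^i\LL_Z)$, where $Z$ is the cuspidal cubic $y^2=x^3$. The element $-1\in\Gm$ acts trivially on $P$ and as $\iota$ on $\mathcal E$. So the anti-invariant part is spanned by the generators of odd weight.

It remains to list the weights. Let $\tau$ be the coordinate of weight $1$ on the normalization $\PP^1$ of $Z$, so that $x=\tau^2$ and $y=\tau^3$.

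For $i=0$, the group $H^0(Z,\cO)$ has weight $0$. The group $H^1(Z,\cO)$ is spanned by the class of $\tau$ and has weight $1$.

For $i=1$ we have $\LL_Z=\Omega^1_Z$. The map from $\Omega^1_Z$ to the direct image of $\Omega^1_{\PP^1}$ has kernel spanned by $2x\,dy-3y\,dx$ and its product with $x$. Its cokernel is spanned by $d\tau$. So $H^0$ has weights $5,7$, and $H^1$ has weights $0,1$.

For $i=2$ the complex is supported at the cusp. With $\Phi=y^2-x^3$, it is the Koszul complex of $(\Phi,\Phi_x,\Phi_y)$ on $\C[x,y]\,dx\wedge dy$. This is quasi-isomorphic to multiplication by $\Phi$ on $\C[x]/(x^2)\,dx\wedge dy$, which is the zero map. So $H^0$ has weights $5,7$, and $H^{-1}$ has weights $11,13$.

In each case the odd weights are positive and occur only in degrees $\geq1-i$. $\blacksquare$

We return to Theorem \ref{van}. By Lemma \ref{flat} and the transitivity triangle of $p$, the sheaf $\Omega^k_{\fX_0}\simeq\wedge^k\LL_{\fX_0}$ has a finite $\iota$-equivariant filtration in the derived category, with graded pieces
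\[
p^*\Omega^j_{\fB_0}\otimes^{L}\wedge^i\LL_{\fX_0/\fB_0},\qquad i+j=k.
\]
See \cite[V.4]{Il}. By the projection formula and Lemma \ref{fibre}, the anti-invariant part of the $q$-th cohomology of such a piece is built from subquotients of the groups
\[
H^{q-r}(\fB_0,\Omega^j_{\fB_0}\otimes L^{-m}),\qquad m\geq1,\quad r\geq1-i.
\]
Here $(q-r)+j\leq q+i+j-1=1$. So all these groups vanish by Lemma \ref{base}. $\blacksquare$

\subsection{Periods and Singularities of the Limit}

\begin{theorem}\label{period}
Let $a$ be an arc with trivial monodromy around $0$. Let $T\subset V_0$ be the smallest rational Hodge substructure whose complexification contains $F^3$. If $[\Omega_t]\in T\otimes\C$ for all small $t\neq0$, then the arc converges.
\end{theorem}

\textbf{Proof:} The hypothesis is preserved by base change and rescaling. So we may use the model $\pi:\fX\to C$ constructed above. By Lemma \ref{smooth} it is enough to show that $\pi$ is smooth.

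\begin{lemma}\label{spec}
The image of the specialization map $\mathrm{sp}:H^3(X_0,\Q)\to V_0$ contains $T$.
\end{lemma}

\textbf{Proof:} The map $\mathrm{sp}$ is a morphism of mixed Hodge structures, so its image $T'$ is a Hodge substructure of $V_0$.

Let $X^\circ\subset X_0$ be a dense Zariski open set along which $\fX$ is a scheme and $\pi$ is smooth. Being square integrable, $\Omega_0$ extends holomorphically to a smooth projective compactification of $X^\circ$. A non-zero holomorphic form on a smooth projective variety is not exact on any dense Zariski open set. So there is a rational $3$-cycle $\gamma$ in $X^\circ$ with $\int_\gamma\Omega_0\neq0$.

This cycle moves to cycles $\gamma_t$ in the nearby fibres. Their Poincar\'e dual $\gamma^*\in V_0$ comes from $H^3_c(X^\circ,\Q)$, so it lies in $T'$. Since $\int_{\gamma_t}\Omega_t$ tends to $\int_\gamma\Omega_0$, the class $\gamma^*$ pairs non-trivially with the limit of $[\Omega_t]$, which lies in $F^3$. Thus $T'$ has a non-zero component of type $(0,3)$, and by conjugation one of type $(3,0)$. As $\dim F^3=1$, we get $T\subset T'$. $\blacksquare$

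We now work analytically over $\Delta$, shrinking it when necessary. By Lemma \ref{spec}, the holomorphic function $t\mapsto[\Omega_t]$ takes its values in $\mathrm{sp}(H^3(X_0,\C)^-)$. Choosing a linear section of $\mathrm{sp}$, we obtain
\[
c\in H^3(X_0,\C)^-\otimes\cO(\Delta)\qquad\text{with}\qquad\mathrm{sp}(c(t))=[\Omega_t].
\]
Since $H^3(X_0,\C)=H^3(\fX|_\Delta,\C)$, the element $c$ defines a section of $R^3\pi_*(\pi^{-1}\cO_\Delta)$.

Consider the truncated relative de Rham complexes
\[
\mathcal K=[\cO\to\Omega^1_{\fX/\Delta}\to\Omega^2_{\fX/\Delta}\to\Omega^3_{\fX/\Delta}],\qquad
\mathcal A=[\cO\to\Omega^1_{\fX/\Delta}\to\Omega^2_{\fX/\Delta}].
\]
Their differentials are $\cO_\Delta$-linear, so their higher direct images are coherent. There is an exact sequence
\begin{equation}\label{seq}
\pi_*\Omega^3_{\fX/\Delta}\to R^3\pi_*\mathcal K\to R^3\pi_*\mathcal A.
\end{equation}
Over the punctured disc it is $F^3\to V_0\otimes\cO\to(V_0\otimes\cO)/F^3$. The map $\pi^{-1}\cO_\Delta\to\mathcal K$ turns $c$ into a section of the middle term, which equals $[\Omega_t]$ for $t\neq0$. So the image of $c$ in $(R^3\pi_*\mathcal A)^-$ is supported at $0$.

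On the other hand, $(R^3\pi_*\mathcal A)^-$ has no torsion. Indeed, by Lemma \ref{flat} the sequence
\[
0\to\mathcal A\xrightarrow{\ t\ }\mathcal A\to\mathcal A_0\to0,\qquad
\mathcal A_0=[\cO_{\fX_0}\to\Omega^1_{\fX_0}\to\Omega^2_{\fX_0}],
\]
is exact. Hence the kernel of $t$ on $(R^3\pi_*\mathcal A)^-$ is a quotient of $\mathbb H^2(\fX_0,\mathcal A_0)^-$. This group is zero by Theorem \ref{van} and GAGA.

It follows that $c$ maps to zero in $R^3\pi_*\mathcal A$. By (\ref{seq}) it comes from a section $\eta$ of $\Omega^3_{\fX/\Delta}$. For $t\neq0$ the holomorphic three-forms $\eta_t$ and $\Omega_t$ have the same cohomology class, so they are equal. Therefore the natural map
\[
\Omega^3_{\fX/\Delta}\to\omega_{\fX/\Delta}
\]
sends $\eta$ to the generator $\Omega$, and it is surjective. For a flat family of local complete intersections the image of this map is $J\cdot\omega_{\fX/\Delta}$, where $J$ is the ideal of maximal minors of the relative Jacobian matrix. So $J$ is the unit ideal, and $\pi$ is smooth. $\blacksquare$

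\section{Boundary Monodromy and Integral Points}

\subsection{A Criterion for Non-Density}

\begin{definition}
Let $Y$ be a variety over $\overline\Q$. A subset of $Y(\overline\Q)$ is integral if, for some $K$ and $S$, it consists of $\cO_{K,S}$-points of a model of $Y$ of finite type over $\cO_{K,S}$.
\end{definition}

Images of integral sets under morphisms are integral, and so are their intersections with closed subvarieties. By the theorems of Chevalley--Weil and Hermite--Minkowski, their preimages under finite \'etale covers are integral as well.

Let $Y\subset\mathbb A^N$ be an irreducible closed subvariety of dimension $n\geq1$ over $\overline\Q$. Let $\V$ be a local system of free $\Z$-modules of finite rank on $Y(\C)$. Choose a projective resolution $\overline Y$ of the closure of $Y$ in $\PP^N$ such that the preimage $D=\bigcup D_j$ of the hyperplane at infinity has simple normal crossings. Put
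\[
\widetilde Y=\overline Y\setminus D,\qquad D_j^\circ=D_j\setminus\bigcup_{i\neq j}D_i.
\]
Let $\Gamma$ be the monodromy group of $\V$ on $\widetilde Y$. Let $\Gamma_j\subset\Gamma$ be its monodromy group on a punctured tubular neighbourhood of $D_j^\circ$, which is defined up to conjugation. We write $\dim\Gamma$ and $\dim\Gamma_j$ for the dimensions of the Zariski closures.

\begin{criterion}\label{crit}
If $\dim\Gamma_j<\dim\Gamma$ for every $j$, then no integral subset of $Y$ is Zariski dense.
\end{criterion}

\textbf{Proof:} We use the following form of the Subspace Theorem, which is the arithmetic General Theorem of Ru and Vojta \cite{RV}. In it $m_S$ is the proximity function and $h$ is the height.

\begin{theorem}\label{rv}
Let $Z$ be a projective variety over a number field $K$, and let $\mathcal L$ be a big line bundle on $Z$. Let $E_1,\dots,E_r$ be non-zero effective Cartier divisors such that, at every point, the equations of those passing through it form a regular sequence. Put
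\[
\beta(\mathcal L,E)=\liminf_{k\to\infty}\frac{\sum_{m\geq1}h^0(\mathcal L^k(-mE))}{k\,h^0(\mathcal L^k)}.
\]
Then for every finite set of places $S$ and every $\varepsilon>0$,
\[
\sum_i\beta(\mathcal L,E_i)\,m_S(z,E_i)\leq(1+\varepsilon)h_{\mathcal L}(z)+O(1)
\]
for all $z\in Z(K)$ outside a proper Zariski closed subset.
\end{theorem}

Let $H=\sum a_jD_j$ be the pullback of the hyperplane at infinity. It is nef and big. For $l\geq1$ let $Y_l\to Y$ be the finite \'etale cover that parametrizes the bases of $\V/3^l\V$. Let
\[
\rho:Z\to\overline Y
\]
be the normalization of $\overline Y$ in a connected component of $\widetilde Y\times_YY_l$. This cover is Galois, and its group is the image of $\Gamma$ modulo $3^l$. Let $e$ be its degree.

The cover is unramified outside $D$. So $Z$ is locally the quotient of a polydisc by a finite diagonal group, and $\rho^{-1}(D_j)$ is locally the image of a coordinate hyperplane. In particular $Z$ is Cohen--Macaulay, and the irreducible components of $\rho^{-1}(D_j)$ are disjoint. Thus
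\[
\rho^*D_j=E_{j1}+\dots+E_{jn_j},
\]
where the $E_{ji}$ are disjoint effective Cartier divisors that the Galois group permutes transitively. Since $\rho$ is finite and $Z$ is Cohen--Macaulay, the whole collection of the $E_{ji}$ satisfies the hypothesis of Theorem \ref{rv}.

The number $n_j$ is the index of the image of $\Gamma_j$ in the image of $\Gamma$ modulo $3^l$. If it stayed bounded as $l$ grows, the $3$-adic closure of $\Gamma_j$ would have finite index in that of $\Gamma$. This would force $\dim\Gamma_j=\dim\Gamma$. So $n_j\to\infty$.

\begin{lemma}\label{beta}
Put $\mathcal L=\cO(\rho^*H)$. If $l$ is large, then $\beta(\mathcal L,E_{ji})\geq2a_j$ for all $i$ and $j$.
\end{lemma}

\textbf{Proof:} Put $b=4\max a_j$. Choose a very ample divisor $P$ on $\overline Y$ such that $P-H$ and all $P+D_j$ are base point free. Let $E=E_{ji}$ and $0\leq m\leq bk$.

The restriction of $\mathcal L^k(-mE)$ to $E$ is the restriction of $\rho^*(kH-mD_j)$, because the other components of $\rho^*D_j$ do not meet $E$. The difference $(1+b)kP-(kH-mD_j)$ is base point free. Hence
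\[
h^0\bigl(E,\mathcal L^k(-mE)|_E\bigr)\leq h^0\bigl(E,(1+b)k\,\rho^*P|_E\bigr)
=\frac{e\,(P^{n-1}\cdot D_j)}{n_j}\,\frac{((1+b)k)^{n-1}}{(n-1)!}+o(k^{n-1}).
\]
On the other hand $h^0(\mathcal L^k)=e\,H^nk^n/n!+o(k^n)$. Subtracting one copy of $E$ at a time, we find for all $m\leq bk$ that
\[
\frac{h^0(\mathcal L^k(-mE))}{h^0(\mathcal L^k)}\geq1-\frac{n\,b\,(1+b)^{n-1}(P^{n-1}\cdot D_j)}{n_j\,H^n}-o(1),
\]
uniformly in $m$ as $k\to\infty$. In the fraction on the right only $n_j$ depends on $l$. So for large $l$ this fraction is less than $1/2$, and then $\beta(\mathcal L,E)\geq b/2$. $\blacksquare$

Fix such an $l$, and suppose that $Y$ has a Zariski dense integral subset. By the Chevalley--Weil theorem we can choose $K$ and $S$ so that $Z$ and the $E_{ji}$ are defined over $K$, and so that a Zariski dense set of points $z\in Z(K)$ maps into $\mathbb A^N(\cO_{K,S})$. For these points
\[
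h_{\mathcal L}(z)=\sum_{i,j}a_j\,m_S(z,E_{ji})+O(1).
\]
Proximity functions of effective divisors are bounded below. So Lemma \ref{beta} and Theorem \ref{rv} with $\varepsilon=1/2$ give
\[
2h_{\mathcal L}(z)\leq\tfrac32h_{\mathcal L}(z)+O(1)
\]
outside a proper closed subset. The images of the remaining points in $\mathbb A^N(K)$ thus have bounded height, and by Northcott's theorem they are finite in number. This contradicts density. $\blacksquare$

\subsection{Monodromy along the Boundary of a Subvariety}

\begin{theorem}\label{drop}
Suppose that $B$ is defined over $\overline\Q$. Let $Y\subset M'$ be any irreducible closed subvariety of positive dimension, with the local system $\V$ of Theorem \ref{moduli}. Then $\dim\Gamma_j<\dim\Gamma$ for every $j$.
\end{theorem}

\textbf{Proof:} Let $\mathbf G$ be the identity component of the Zariski closure of $\Gamma$. By Deligne's theorem it is semisimple. See \cite[4.2]{De} and \cite{An1}. Suppose that $\dim\Gamma_j=\dim\Gamma$. Then the Zariski closure of $\Gamma_j$ contains $\mathbf G$.

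The monodromy $\gamma$ of a small loop around $D_j$ is central in $\Gamma_j$, so it commutes with $\mathbf G$. Some power of $\gamma$ lies in $\mathbf G$, hence in its finite centre. So $\gamma$ has finite order. Being trivial modulo $3$, it is the identity. Therefore the VHS extends to $\widetilde Y\cup D_j^\circ$, and $\Gamma_j$ is the monodromy group of its restriction to $D_j^\circ$.

Let $z$ be a very general complex point of $D_j^\circ$. The Mumford--Tate group at $z$ contains the identity component of the algebraic monodromy group of $D_j^\circ$ \cite[Theorem 1]{An1}, which is $\mathbf G$. Let $T\subset\V_z\otimes\Q$ be the smallest Hodge substructure whose complexification contains $F^3$. The orthogonal projector onto $T$ is a Hodge endomorphism, so it commutes with $\mathbf G$. It is therefore a flat section of $\mathrm{End}(\V\otimes\Q)$ on a connected finite \'etale cover of $\widetilde Y\cup D_j^\circ$.

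This section has type $(0,0)$ at one point. By the theorem of the fixed part \cite[Theorem 7.22]{Sch} it has type $(0,0)$ everywhere. So at all points near $z$ the space $T$ remains a Hodge substructure, with the same Hodge numbers. In particular $T\otimes\C$ contains $F^3$ at all these points.

Take a smooth curve $C\subset\overline Y$ through $z$ that is transversal to $D_j$, and let $z$ be its origin. The map $C^*\to Y$ tends to infinity at $z$. As $Y$ is closed in $M'$ and $M'\to M$ is finite, the map $C^*\to M$ does not extend over $z$. After shrinking $C$ and a finite base change, the map $C^*\to M'$ lifts to $U'$. We obtain an arc that has trivial monodromy, satisfies $[\Omega_t]\in T\otimes\C$ for all small $t$, and does not converge. This contradicts Theorem \ref{period}. $\blacksquare$

\subsection{Finiteness}

\begin{theorem}\label{fin}
Suppose that $B$ is defined over $K$. Let $\cH$ be a scheme of finite type over $\cO_{K,S}$, and let $\phi:\cH_K\to[U/G]$ be a morphism to the quotient stack. Then the objects $\phi(x)$ with $x\in\cH(\cO_{K,S})$ form finitely many $K$-isomorphism classes.
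\end{theorem}

\textbf{Proof:} Every integral subset of $M'$ is finite. Otherwise its Zariski closure would have an irreducible component $Y$ of positive dimension, and this is excluded by Theorem \ref{drop} and Criterion \ref{crit}.

Over $\overline\Q$, pull back the finite \'etale cover $[U'/G]\to[U/G]$ by $\phi$. We get a finite \'etale cover of $\cH_{\overline\Q}$ with a morphism to $M'$. The preimage of $\cH(\cO_{K,S})$ in this cover is integral, so its image in $M'$ is finite. Hence the objects $\phi(x)$ form finitely many isomorphism classes over $\overline\Q$.

It remains to bound the twists. By Theorem \ref{moduli}B the diagonal of $[U/G]$ is finite and unramified. So the scheme of isomorphisms between $\phi(x)$ and $\phi(x')$ is finite and unramified over $\cH_K\times\cH_K$. After enlarging $S$, it extends to a finite unramified scheme over $\cH\times\cH$.

Suppose that $x,x'\in\cH(\cO_{K,S})$ give geometrically isomorphic objects. Then these objects become isomorphic over an extension of $K$ that has bounded degree and is unramified outside $S$. By the Hermite--Minkowski theorem all such extensions lie in one finite Galois extension $K'/K$. For fixed $x$, the $K$-isomorphism class of $\phi(x')$ is therefore determined by an element of the finite set
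\[
H^1\bigl(\mathrm{Gal}(K'/K),\Aut(\phi(x)_{K'})\bigr).\qquad\blacksquare
\]

\textbf{Proof of Theorem \ref{main}:} By Scholl's theorem \cite{Sc}, the del Pezzo surfaces over $K$ with good reduction outside $S$ form finitely many isomorphism classes. So we may fix the surface $B$ over $K$. Enlarge $S$ so that $\cO_{K,S}$ is a principal ideal domain.

The triples consisting of a tri-anticanonically embedded del Pezzo surface of degree $K_B^2$ and sections $f$, $g$ with smooth Weierstrass model are parametrized by a scheme of finite type over $\cO_{K,S}$. Every model as in Definition \ref{good} gives an $\cO_{K,S}$-point of this scheme. In its generic fibre, the locus where the surface is geometrically isomorphic to $B$ is the preimage of one orbit of the projective linear group. It is closed by Lemma \ref{jump}. Let $\cH$ be its closure.

Over $\cH_K$ the family of surfaces is \'etale locally trivial, so the Weierstrass data define a morphism $\cH_K\to[U/G]$. Theorem \ref{fin} now applies. $\blacksquare$

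\textbf{Proof of Theorem \ref{main2}:} Smooth threefolds of degree $d$ in $\PP^N_\C$ have finitely many Hilbert polynomials. Take the Hilbert scheme over $\cO_{K,S}$ of smooth subschemes with these polynomials. The varieties of type $X_{18}$ fill a union of connected components of its generic fibre. Let $\cH$ be the closure of this union, with its reduced structure. By Theorem \ref{x18} of the Appendix, the family over $\cH_K$ is induced by a morphism to $[U/G]$ with $B=\PP^2$. Theorem \ref{fin} applies again. $\blacksquare$

\section{Appendix. Smooth Deformations of the Elliptic Threefold over the Plane}

\begin{theorem}\label{x18}
Let $B=\PP^2$. Every complex variety of type $X_{18}$ is isomorphic to $X_a$ for some $a\in U$. Every smooth projective family of such varieties over a reduced scheme of finite type over $K$ is induced by a morphism to $[U/G]$.
\end{theorem}

\textbf{Proof:} Let $X=X_a$ with $a\in U$. Theorem \ref{van} for the constant arc gives $H^2(X,\C)^-=0$, and $X/\iota$ is a $\PP^1$-bundle over $\PP^2$. So $H^2(X,\Q)$ is spanned by $\sigma$ and $p^*L$.

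On any Weierstrass model with $L$ ample, the class $\sigma+p^*L$ is semiample. Indeed, $x$ is a section of $\cO(2\sigma)\otimes p^*L^2$ with no zero on $\sigma$, and the powers of $L$ supply sections away from $\sigma$. This class is positive on the fibres of $p$ and trivial on $\sigma$. Hence
\begin{equation}\label{ample}
m\sigma+m'p^*L\ \text{ is ample if and only if }\ m'>m>0.
\end{equation}
One edge of this cone defines $p$, and the other contracts exactly $\sigma$. So every isomorphism between two threefolds $X_a$ respects the fibrations and the zero sections, and it is given by an element of $G$.

\textbf{Openness.} Consider a smooth projective family with $X$ as a fibre. We have
\[
H^2(X,\cO)=0,\qquad H^1(X,p^*\cO(1))=0,\qquad H^1(\sigma,N_\sigma)=H^1(\PP^2,\cO(-3))=0.
\]
So over an \'etale neighbourhood in the base, the line bundle $p^*\cO(1)$, its three sections and the divisor $\sigma$ all extend. After shrinking the neighbourhood, we get a flat fibration over $\PP^2$ by reduced irreducible curves of arithmetic genus one, with a section in the smooth locus. Such a fibration has a Weierstrass equation. So the family is \'etale locally pulled back from $U$.

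\textbf{Closedness.} Let $\cX'\to C$ be a smooth projective family that is given over $C^*$ by an arc. Its monodromy around $0$ is trivial, so we have the models $\fX$ and $\cX$ of Section 3.

By Theorem \ref{model}C, a resolution of the prime divisor $X_0\subset\cX$ carries a non-zero holomorphic three-form. So $X_0$ is not ruled. Every exceptional divisor over the smooth variety $\cX'$ is ruled, by Abhyankar's theorem. Hence $X_0$ is the birational transform of the central fibre of $\cX'$, and the two families are isomorphic in codimension one.

A relatively ample class on $\cX'$ restricts on the generic fibre to a class as in (\ref{ample}). The argument for (\ref{ample}) shows that its transform on $\cX$ is $\Q$-Cartier and relatively ample. Therefore $\cX\cong\cX'$. The map $\fX\to\cX$ is an isomorphism outside finitely many curves, so by purity of the branch locus it is an isomorphism. Thus $\pi$ is smooth, and by Lemma \ref{smooth} the central fibre is of the form $X_a$.

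Openness and closedness give the first assertion. A family as in the second assertion is then \'etale locally pulled back from $U$. By the description of the isomorphisms above, these local maps glue to a morphism to $[U/G]$. $\blacksquare$

\end{document}
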